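\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\bE}{\mathbb E}
\newcommand{\sP}{\mathsf P}
\newcommand{\sH}{\mathsf H}

\begin{document}

\title[Type II blowup for every energy supercritical NLS]{Type II blowup at every power rate for every focusing energy supercritical nonlinear Schr\"odinger equation}
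\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $i\partial_t\psi+\Delta\psi+|\psi|^{2p}\psi=0$ on $\R^d$ in the whole energy supercritical range: $d\ge3$, and $p>\frac2{d-2}$ is real. For every $\nu>0$ we construct a radial solution of finite mass and energy that blows up at $t=0$ by concentrating the stationary state $Q$,
\[
\psi(t,x)=\lambda^{\frac1p}(t)Q(\lambda(t)x)+\zeta(t,x),\qquad \lambda(t)=t^{-\frac12-\nu}.
\]
The Sobolev norms below scaling stay bounded, and the radiation $\zeta$ converges. This removes from a recent theorem of X.~Li the lower bound on $\nu$, the nonresonance hypothesis, the integrality of $p$, and the Joseph--Lundgren condition together with the restriction $d\ge11$. Below the Joseph--Lundgren exponent the linearized energy has infinitely many negative directions. The main new ingredient is a Carleman estimate for the linearized equation that does not require this energy to be positive.
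\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}

This paper concerns the equation
\begin{equation}\label{NLS}
i\partial_t\psi+\Delta\psi+|\psi|^{2p}\psi=0,\qquad x\in\R^d,
\end{equation}
which conserves the mass $\int|\psi|^2$ and the energy $\frac12\int|\nabla\psi|^2-\frac1{2p+2}\int|\psi|^{2p+2}$. The symmetry $\psi\mapsto\lambda^{1/p}\psi(\lambda^2t,\lambda x)$ preserves the $\dot H^{s_c}$ norm, where $s_c=\frac d2-\frac1p$. Our only standing assumption is
\begin{equation}\label{super}
d\ge3,\qquad s_c>1,\qquad\text{that is,}\quad p\in\Big(\frac2{d-2},\infty\Big).
\end{equation}
We place the singularity at $t=0$ and approach it from $t>0$; the solution $\bar\psi(T-t)$ then blows up forward in time. The blowup is of type II if $t^{\frac1{2p}}\|\psi(t)\|_{L^\infty}$ is unbounded.

Let $Q$ be the radial solution of $\Delta Q+Q^{2p+1}=0$ with $Q(0)=1$. It is positive and behaves at infinity like the singular solution $c_\infty r^{-1/p}$, where $c_\infty^{2p}=\frac1p(d-2-\frac1p)$. The next terms of its tail are governed by the roots $\lambda_\pm$ of
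\begin{equation}\label{char}
\sP_+(z)=z^2+2(s_c-1)z+2pc_\infty^{2p}.
\end{equation}
These roots are real and distinct exactly when $2p+1$ exceeds the Joseph--Lundgren exponent \cite{JL},
\[
p_{JL}=1+\frac4{d-4-2\sqrt{d-1}}\quad(d\ge11),\qquad p_{JL}=\infty\quad(d\le10).
\]
For $2p+1<p_{JL}$ they are complex conjugate. We label them so that $\Re\lambda_-\le\Re\lambda_+$ and set
\[
a=-\Re\lambda_+\in(0,s_c-1].
\]
Thus $a=|\lambda_+|$ if $2p+1>p_{JL}$, and $a=s_c-1$ otherwise.

\subsection{Previous results}

Blowup by concentration of a stationary state was first understood for parabolic equations. For the supercritical heat equation, Herrero and Vel\'azquez \cite{HV} found type II solutions above $p_{JL}$, and Seki \cite{Se} treated the exponent $p_{JL}$ itself. Between the Sobolev exponent and $p_{JL}$, Matano and Merle \cite{MM} proved under mild assumptions that radial type II blowup does not occur.

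For dispersive equations, Krieger, Schlag and Tataru \cite{KST1,KST2} showed that a continuum of rates can be prescribed in energy critical wave problems. The full range of power rates for the quintic wave equation was reached in \cite{KS}. Perelman \cite{Pe} adapted this idea to Schr\"odinger maps by matching expansions in an inner, a self-similar and a remote region; see also \cite{BMP}. For the three dimensional energy critical case of \eqref{NLS}, we refer to Ortoleva and Perelman \cite{OP}, Schmid \cite{Sc} and Kim \cite{Kim}.

In the range \eqref{super}, Merle, Rapha\"el and Rodnianski \cite{MRR} constructed smooth solutions concentrating $Q$ at the quantized rates $\lambda\simeq t^{-L/|\lambda_+|}$, where $L>|\lambda_+|/2$ is an integer. They assume that $p$ is an integer, that $2p+1>p_{JL}$, and some further technical conditions. Collot \cite{Co} proved the analogue for the wave equation.

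The work closest to ours is that of Li \cite{Li1}, who obtained the rates $\lambda=t^{-1/2-\nu}$ when
\begin{equation}\label{Li}
d\ge11,\qquad p\in\mathbb N^*,\qquad 2p+1>p_{JL},\qquad \nu>\frac{\lfloor d/2\rfloor+1-s_c}{2|\lambda_+|},
\end{equation}
and $(d,p)$ satisfies a nonresonance condition (H1). The later paper \cite{Li2} constructs solutions with several bubbles, at quantized rates and in large dimensions.

All these supercritical results use $2p+1>p_{JL}$, which makes the linearized energy at $Q$ positive. We know of no construction of solutions of \eqref{NLS} concentrating $Q$ in finite time with $s_c>1$ and $2p+1\le p_{JL}$. The endpoint is mentioned as open in \cite{HQSW}.

\subsection{Main result}

We show that none of the conditions \eqref{Li} and (H1) is needed.

\begin{theorem}[Type II blowup at every power rate]\label{main}
Let $d\ge3$, let $p>\frac2{d-2}$ be real, and let $\nu>0$. Set
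\[
\lambda(t)=t^{-\frac12-\nu},\qquad s_*=s_c+2\nu a.
\]
There are $T>0$ and a radial classical solution $\psi$ of \eqref{NLS}, belonging to $C((0,T],H^s\cap L^\infty)$ for every $0\le s<s_*$, such that
\[
\psi(t,x)=\lambda^{\frac1p}(t)Q(\lambda(t)x)+\zeta(t,x)
\]
and the following holds as $t\to0$.

\smallskip\noindent
{\rm(i) Norms above scaling.} We have $\|\zeta(t)\|_{L^\infty}=o(\lambda^{1/p})$, and $\|\zeta(t)\|_{\dot H^s}=o(\lambda^{s-s_c})$ for $s_c<s<s_*$. In particular
\[
\|\psi(t)\|_{L^\infty}=(1+o(1))\,t^{-\frac1p(\frac12+\nu)},\qquad
\|\psi(t)\|_{\dot H^s}=(\|Q\|_{\dot H^s}+o(1))\,t^{-(\frac12+\nu)(s-s_c)}.
\]

\noindent
{\rm(ii) Norms below scaling.} For $0\le s<s_c$, the norm $\|\psi(t)\|_{H^s}$ stays bounded.

\smallskip\noindent
{\rm(iii) Convergence of the radiation.} There is a radial function $\zeta^*$, lying in $\dot H^s$ for all $s_c<s<s_*$, such that
\[
\|\zeta(t)-\zeta^*\|_{\dot H^s}\to0\qquad\text{for}\quad s_c<s<\min\Big\{s_*,\,s_c+\frac{4\nu}{1+2\nu}\Big\}.
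\]
\end{theorem}

\noindent{\em Comments on Theorem \ref{main}.}

\medskip\noindent{\em 1. The range of the parameters.}
The value $\nu=0$ is the self-similar rate, so every power rate of type II occurs. For $s_c<1$ there is no positive stationary state \cite{GS}. The theorem covers, for example, the cubic equation for $d\ge5$, the quintic equation for $d\ge4$ and the septic equation for $d=3$. Under \eqref{Li} and (H1) it contains the conclusions of \cite[Theorem 1.1]{Li1}, and it adds that the mass is finite.

\medskip\noindent{\em 2. Comparison with the heat equation.}
The nonexistence theorem of \cite{MM} has no analogue for \eqref{NLS}. In our construction the difference appears in the self-similar region. For the heat equation one of the two branches of solutions grows like a Gaussian and has to be absent. For \eqref{NLS} this branch oscillates and decays, so it can be kept, whether or not $\lambda_\pm$ are real.

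\medskip\noindent{\em 3. The linear estimate.}
If $2p+1<p_{JL}$, the operator $-\Delta-(2p+1)Q^{2p}$ has infinitely many negative eigenvalues. One cannot expect a polynomial bound on the linearized propagator as in \cite{Li1}. We only need a right inverse of the linearized operator, and we obtain it by duality from a Carleman estimate. The proof uses no spectral information beyond the coercivity of $-\Delta-Q^{2p}$, which holds whenever $s_c>1$.

\medskip\noindent{\em 4. What is not proved.}
The data have the regularity $H^s$, $s<s_*$, which is as high as we wish if $\nu$ is large. We do not know whether $H^\infty$ data can concentrate $Q$ when $2p+1\le p_{JL}$. We make no claim of stability or uniqueness, and the method does not cover $s_c=1$.

\subsection{Strategy of the proof}\label{strategy}

We first build an approximate solution whose error vanishes to infinite order as $t\to0$ and as $|x|\to\infty$. We then correct it to an exact solution. The first step is best described in terms of symbols.

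\medskip\noindent{\em Notation.} Put $m=\frac1p$, $\kappa=\frac12+\nu$, $F(u)=|u|^{2p}u$, $Q_\lambda=\lambda^mQ(\lambda x)$, and
\[
b=t^\nu,\quad r=|x|,\quad \rho=\lambda r,\quad y=\frac r{\sqrt t}=b\rho,\quad \ell=\frac{\la\rho\ra}\lambda,\quad \xi=\frac{\ell^2}t=y^2+b^2 .
\]
Time runs over $(0,T_0]$, and $T_0$ is decreased finitely many times. We fix a smooth $\Theta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We also fix a smooth function $0<\varpi(r)\le1$ equal to $1$ for $r\le1$ and to $r^{m-\frac{d+1}2}$ for $r\ge2$.

Given a weight $w$ on a region of space-time, $S(w)$ is the space of smooth functions $U(t,x,\phi)$, radial in $x$ and $2\pi$-periodic in $\phi$, such that
\[
\ell^{|\alpha|}\big|(t\partial_t)^j\partial_x^\alpha\partial_\phi^kU\big|\le C_{j,\alpha,k}\,w\qquad\text{for all }j,\alpha,k.
\]
A symbol is the sum of its \emph{mean} in $\phi$ and its \emph{oscillating part}. The symbols independent of $\phi$ form $S_0(w)$, and those of mean zero form $S_*(w)$. A symbol \emph{represents} the function $U(t,x,r^2/4t)$, and a function belongs to a class if it has a representative in that class. On $\{y\le2\}$ every function in $S(w)$ is in $S_0(w)$. An exponent $\gamma\pm$ means that the statement holds with $\gamma\pm\epsilon$ for every small $\epsilon>0$. A function is \emph{negligible} if all its derivatives are $O(t^K\la x\ra^{-K})$ for every $K$.

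We use two elementary rules. First, let $U\in S(1)$ take its values in a closed disc near which $\Phi$ is smooth. Then $\Phi(U)\in S(1)$. If the oscillating part of $U$ is in $S(w)$, so is that of $\Phi(U)$, by Taylor's formula at the mean of $U$.

Second, let $0<h\in S_0(h)$ and $U\in S(wh^\gamma)$. As $\epsilon\to0$, the symbol $\Theta(h/\epsilon)U$ is bounded in $S(wh^\gamma)$ and tends to $0$ in $S(wh^{\gamma'})$ for $\gamma'<\gamma$. For fixed $\epsilon$ it differs from $U$ by an element of $S(wh^K)$, for all $K\ge\gamma$. Hence, if $U_j\in S(wh^{\gamma_j})$ with $\gamma_j\uparrow\infty$, and $\epsilon_j\to0$ fast enough, then
\[
U=\sum_j\Theta(h/\epsilon_j)U_j\qquad\text{satisfies}\qquad U-\sum_{j<J}U_j\in S(wh^{\gamma_J})\quad\text{for all }J.
\]
We call $U$ a \emph{Borel sum} with respect to $h$. Countably many such requirements can be met at the same time.

The weights we need are
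\[
W=\ell^{-m}\varpi,\qquad W_0=r^{-m}\min\{r,1\}^{2\nu a-},\qquad W_*=r^{-\frac d2}(t/r)^{s_*-}.
\]

\begin{proposition}\label{approx}
Assume \eqref{super}, and let $\nu>0$ and $0<\delta_0<\frac12$. There are $T_0>0$, a smooth radial function $\psi^{ap}$ on $(0,T_0]\times\R^d$, and a function $\zeta^*(r)$ with $|(r\partial_r)^k\zeta^*|\lesssim_kW_0$ for all $k$, with the following properties.

\smallskip\noindent
{\rm(i)} The error $R^{ap}=i\partial_t\psi^{ap}+\Delta\psi^{ap}+F(\psi^{ap})$ is negligible.

\smallskip\noindent
{\rm(ii)} $\psi^{ap}$ has a representative in $S(W)$, with oscillating part in $S(W_*)$, such that
\[
\big|\psi^{ap}/(Q_\lambda\varpi)-1\big|\le\delta_0\qquad\text{for all }(t,x,\phi).
\]

\noindent
{\rm(iii)} For $y\le2$ we have $\psi^{ap}=Q_\lambda(1+\omega)$, where $\omega\in S_0(\xi\la\rho\ra^{-a+})$ and $\Re\omega\in S_0(\xi^2)$.

\smallskip\noindent
{\rm(iv)} For $y\ge1$ we have $\psi^{ap}-Q_\lambda-\zeta^*\in S_0(W_0\,y^{-\epsilon_0})+S_*(W_*)$, where $\epsilon_0=\frac12\min\{1,a\}$.
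\end{proposition}

Sections \ref{inner}--\ref{whole} prove this proposition. We follow the three-region scheme of \cite{Pe,OP,Li1}, but we allow complex exponents and logarithms, so that resonances do no harm. The approximate solution never vanishes, hence $F$ is smooth along it for every real $p$. This way of handling a rough nonlinearity comes from Cazenave and Naumkin \cite{CN}.

Section \ref{exact} constructs the exact solution. The Carleman estimate combines the logarithmic convexity method \cite{AN,Lev} with an energy corrected by a localized scaling field, as in \cite{RS,Li1}. Deriving solvability from such an estimate is classical \cite{Ho}. A right inverse in spaces with polynomial time weights is also used by Kadar \cite{Ka} for the quintic wave equation.

\section{Approximate solution in the inner region}\label{inner}

\subsection{General scheme}

If $\psi=r^{-m}q$, the left side of \eqref{NLS} equals $r^{-m-2}\cE(q)$, where
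\begin{equation}\label{E}
\cE(q)=ir^2\partial_tq+(r\partial_r)^2q+2(s_c-1)r\partial_rq+F(q)-c_\infty^{2p}q .
\end{equation}
Let $\cP^\gamma$ be the class of smooth functions on $(0,\infty)$ that have, as $\rho\to\infty$, a termwise differentiable asymptotic expansion in the functions $\rho^\beta\log^j\rho$, with $\beta\in\mathbb C$ and $\Re\beta\le\gamma$. Only finitely many terms are allowed in each half-plane $\Re\beta\ge-K$.

Write $\vartheta=\rho\partial_\rho$. We use a standard fact, which follows by variation of constants. Suppose that $\sP_+(\vartheta)f=g$, and that $g$ is a finite sum of such terms plus a remainder whose $\vartheta$-derivatives are all $O(\rho^{\gamma'})$. Then $f$ has the same form, with remainder $O(\rho^{\gamma'+})$. The exponents of $f$ are those of $g$ and $\lambda_\pm$.

\begin{lemma}\label{lemQ}
The function $Q$ is positive and decreasing, $Q\simeq\la\rho\ra^{-m}$, and $q_0=\rho^mQ$ satisfies $q_0-c_\infty\in\cP^{-a}$.
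\end{lemma}

\begin{proof}
This is classical. We have $\vartheta^2q_0+2(s_c-1)\vartheta q_0+F(q_0)-c_\infty^{2p}q_0=0$. Since $s_c>1$, the quantity
\[
\tfrac12(\vartheta q_0)^2+\tfrac1{2p+2}|q_0|^{2p+2}-\tfrac12c_\infty^{2p}q_0^2
\]
decreases from its limit $0$ at $\rho=0$, and is negative for $\rho>0$. So $q_0$ is positive and bounded. By LaSalle's principle it converges to $c_\infty$. This equilibrium is a sink with eigenvalues $\lambda_\pm$, so $q_0-c_\infty=O(\rho^{-a+})$. Now $\sP_+(\vartheta)(q_0-c_\infty)$ is an analytic function of $q_0-c_\infty$ vanishing to second order, and iterating the fact above gives the expansion. Finally $(\rho^{d-1}Q')'<0$, so $Q'<0$.
\end{proof}

We look for a formal solution $\psi=\lambda^m\sum_{k\ge0}b^{2k}\chi_k(\rho)$ with $\chi_0=Q$. Let
\[
\Lambda=m+\vartheta,\qquad L_+=-\Delta-(2p+1)Q^{2p},\qquad L_-=-\Delta-Q^{2p}.
\]
Expanding $F$ at $Q$, we get for $k\ge1$
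\begin{equation}\label{rec}
L_+\Re\chi_k+iL_-\Im\chi_k=i\big(2\nu(k-1)-\kappa\Lambda\big)\chi_{k-1}+N_k .
\end{equation}
Here $N_k$ is a linear combination of products $Q^{2p+1-j}\chi_{k_1}\cdots\chi_{k_j}$, some factors being conjugated, with $j\ge2$, $k_l\ge1$ and $\sum k_l=k$.

\subsection{Analysis of the functions $\chi_k$}

\begin{lemma}\label{lemchi}
The system \eqref{rec} has a solution with $\chi_k$ smooth and radial on $\R^d$, $\chi_k\in\cP^{2k-m-a}$ for $k\ge1$, and $\Re\chi_1=0$.
\end{lemma}

\begin{proof}
We have $\Lambda Q=\rho^{-m}\vartheta q_0\in\cP^{-m-a}$. By induction, the right side $g$ of \eqref{rec} is smooth on $\R^d$ and lies in $\cP^{2k-2-m-a}$. For $k=1$ it is purely imaginary.

Let $\Re\chi_k$ be the regular radial solution of $L_+\Re\chi_k=\Re g$ that vanishes at $0$. Then $f=\rho^m\Re\chi_k$ solves
\[
\sP_+(\vartheta)f=-\rho^{m+2}\Re g-(2p+1)(q_0^{2p}-c_\infty^{2p})f .
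\]
Gronwall's lemma bounds $f$ by a power of $\rho$. Each use of the fact above improves the remainder by $\rho^{-a+}$, so $f\in\cP^{2k-a}$.

Since $L_-Q=0$, the regular radial solutions of $L_-\Im\chi_k=\Im g$ are given by
\[
\Big(\frac{\Im\chi_k}Q\Big)'=-\rho^{1-d}Q^{-2}\int_0^\rho\Im g\;Q\,s^{d-1}\,ds .
\]
The integral lies in $\cP^{2k-a+2s_c-2}$, because this exponent is positive. Hence the right side lies in $\cP^{2k-a-1}$, and it has a primitive in $\cP^{2k-a}$. We choose that primitive.
\end{proof}

\subsection{Estimate of the approximate solution in the inner region}

The $k$-th term $\lambda^mb^{2k}\chi_k$, $k\ge1$, lies in $S_0(\ell^{-m}\xi^k\la\rho\ra^{-a+})$. Let $\psi_{in}$ be the sum of $Q_\lambda$ and a Borel sum of these terms with respect to $\xi$. We use it only for $y\le2b^{1/2}$, where $\xi\lesssim b$. There, \eqref{rec} and Taylor's formula show that the error of $\psi_{in}$ is negligible. Since $\Re\chi_1=0$, the function $\psi_{in}$ satisfies Proposition \ref{approx}(iii) in this region.

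\section{Approximate solution in the self-similar region}\label{ss}

\subsection{General scheme}

Put $q_k=\rho^{m-2k}\chi_k$, so that $q_k\in\cP^{-a}$ for $k\ge1$. The inner series is $r^{-m}\sum_ky^{2k}q_k(\rho)$. Expanding every $q_k$ at infinity gives a formal solution of $\cE(q)=0$,
\begin{equation}\label{double}
c_\infty+\sum_{\Re\beta\ge a}\ \sum_{k\ge0}y^{2k}\rho^{-\beta}\big(\Pi^+_{k,\beta}+i\Pi^-_{k,\beta}\big)(\log\rho).
\end{equation}
The polynomials $\Pi^+_{k,\beta}$ come from $\Re q_k$ and the polynomials $\Pi^-_{k,\beta}$ from $\Im q_k$. Let $\sP_-(z)=z(z-\lambda_+-\lambda_-)$. Identifying coefficients in \eqref{E}, we find
\[
\sP_\pm(2k-\beta+\partial)\Pi^\pm_{k,\beta}=\pm(1-k+\kappa\beta-\kappa\partial)\Pi^\mp_{k-1,\beta}+\cdots,
\]
where $\partial$ differentiates the polynomial. The dots are products of at least two polynomials $\Pi^\pm_{k_l,\beta_l}$ with $\sum k_l=k$ and $\sum\beta_l=\beta$.

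Induction on $\lfloor\Re\beta/a\rfloor$, and then on $k$, has two consequences. First, every exponent $\beta$ that occurs lies in the additive semigroup $\Gamma$ generated by $2$, $-\lambda_+$ and $-\lambda_-$. Second, for fixed $\beta$ the degree of $\Pi^\pm_{k,\beta}$ is bounded in $k$. Indeed, $\sP_\pm(2k-\beta+\partial)$ preserves degrees for all but finitely many $k$.

Let $\mathcal M=\{\nu\Re\beta:\beta\in\Gamma,\ \Re\beta\ge a\}$. This set is discrete and closed under addition, and its minimum is $\nu a$. For $\mu\in\mathcal M$, let $\bE_\mu$ be the complex span of the functions
\[
t^{\nu\beta}\log^jt,\qquad\beta\in\Gamma,\quad\nu\Re\beta=\mu,\quad j\le j_\mu .
\]
We take the integers $j_\mu$ larger than the degrees above and such that $\bE_\mu\bE_{\mu'}\subset\bE_{\mu+\mu'}$. The space $\bE_\mu$ is finite dimensional and is invariant under conjugation and under $t\partial_t$. The eigenvalues of $t\partial_t$ on it have real part $\mu$. Since $\rho=t^{-\nu}y$, the series \eqref{double} is $c_\infty+\sum_\mu\hat v_\mu$, where $\hat v_\mu$ is a formal expansion at $y=0$ with coefficients in $\bE_\mu$.

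In the variables $(t,y)$ we have $\cE(c_\infty+v)=y^2\cL v+\cG(v)$, with
\[
\cL=\partial_y^2+\Big(\frac{2s_c-1}y-\frac{iy}2\Big)\partial_y+it\partial_t+\frac{2pc_\infty^{2p}}{y^2}\Re,\qquad
\cG(v)=F(c_\infty+v)-F(c_\infty)-F'(c_\infty)v .
\]
So the $\hat v_\mu$ formally solve the ordinary differential systems
\begin{equation}\label{ode}
y^2\cL v_\mu=-\cG_\mu\qquad\text{in }\bE_\mu .
\end{equation}
Here $\cG_\mu$ collects the terms of weight $\mu$ in the Taylor series of $\cG(\sum v_{\mu'})$. It is a linear combination of products of at least two factors $v_{\mu_l}$ or $\bar v_{\mu_l}$, with $\sum\mu_l=\mu$.

\subsection{Analysis of the functions $v_\mu$}

Let $\cS^\gamma$ be the space of $\bE_\mu$-valued functions $U(y,\phi)$, $y\ge1$, periodic in $\phi$, whose derivatives $(y\partial_y)^j\partial_\phi^kU$ are all $O(y^{\gamma+})$. Define $\cS_0^\gamma$ and $\cS_*^\gamma$ as before, and evaluate at $\phi=y^2/4$.

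\begin{lemma}\label{lemv}
The systems \eqref{ode} have solutions $v_\mu\in C^\infty((0,\infty),\bE_\mu)$ with the termwise differentiable expansions $\hat v_\mu$ at $y=0$. There are $f_\mu\in\bE_\mu$ such that, for $y\ge1$,
\begin{equation}\label{vinf}
v_\mu\in f_\mu(ty^2)+\cS_0^{2\mu-2}+\cS_*^{2\mu-2s_*}.
\end{equation}
\end{lemma}

\begin{proof}
We argue by induction on $\mu$.

\smallskip\noindent{\bf Step 1. The origin.} By Borel's lemma there is a function with expansion $\hat v_\mu$. It solves \eqref{ode} up to $O(y^\infty)$. The point $y=0$ is regular singular, so the fundamental matrix and its inverse grow at most like a power of $1/y$. Variation of constants from $0$ removes the error with a correction that is $O(y^\infty)$. The solution extends to $(0,\infty)$ because the system is linear.

\smallskip\noindent{\bf Step 2. Rapidly decaying sources.} If $\cL v=g$, put $v_1=\frac2{iy}\partial_yv$ and $v_0=v-v_1$. For $y\ge1$,
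\[
|\partial_yv_0|+\big|\partial_yv_1-\tfrac{iy}2v_1\big|\lesssim y^{-1}(|v_0|+|v_1|+|g|).
\]
Multiplication by $iy/2$ is skew for a Hermitian norm on $\bE_\mu$. So the propagator is polynomially bounded in both directions. Integrating from infinity, we see that if $g$ and its derivatives are $O(y^{-\infty})$, then $\cL v=g$ has a solution with the same property.

\smallskip\noindent{\bf Step 3. Sources in $\cS^\gamma$.} For $U=\sum_kU_ke^{ik\phi}\in\cS^\gamma$ we have, modulo $\cS^{\gamma-2}$,
\[
\cL U=\sum_ke^{ik\phi}\Big[(k-k^2)\frac{y^2}4+i\Big(\big(k-\tfrac12\big)y\partial_y+ks_c+t\partial_t\Big)\Big]U_k .
\]
The omitted terms preserve $\cS_0$ and $\cS_*$. Let $g\in\cS^\gamma$. For $k\ne0,1$ we divide $g_k$ by $(k-k^2)y^2/4$. For $k=0$ and $k=1$ the bracket is a first order Euler operator. Its kernel consists of the functions
\begin{equation}\label{kernel}
f(ty^2)\quad(k=0),\qquad y^{-2s_c}\tilde f(ty^{-2})\quad(k=1),\qquad f,\tilde f\in\bE_\mu .
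\end{equation}
Up to logarithms, their sizes are $y^{2\mu}$ and $y^{-2s_c-2\mu}$. We integrate from infinity if $\gamma$ is smaller than the corresponding exponent, and from $y=1$ otherwise.

This gives $U\in\cS^\gamma$ with $\cL U-g\in\cS^{\gamma-2}$. We iterate, take a Borel sum with respect to $1/y$, and apply Step 2. Thus $\cL v=g$ has a solution in $\cS_0^\gamma$ if $g\in\cS^\gamma_0$, and a solution in $\cS_*^\gamma+\cS_0^{-\infty}$ if $g\in\cS_*^\gamma$.

\smallskip\noindent{\bf Step 4. Conclusion.} Starting from \eqref{kernel}, Step 3 produces solutions of $\cL v=0$ in
\[
f(ty^2)+\cS_0^{2\mu-2}\qquad\text{and in}\qquad e^{i\phi}y^{-2s_c}\tilde f(ty^{-2})+\cS_*^{-2s_c-2\mu-2}+\cS_0^{-\infty}.
\]
Let $f$ and $\tilde f$ run over a real basis of $\bE_\mu$. The leading terms show that the resulting $4\dim_{\mathbb C}\bE_\mu$ solutions are independent over $\R$, so they span all solutions. They have the form \eqref{vinf}, since $-2s_c-2\mu\le2\mu-2s_*$ for $\mu\ge\nu a$.

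By induction, $y^{-2}\cG_\mu\in\cS_0^{2\mu-2}+\cS_*^{2\mu-2s_*-2}$. So Step 3 also gives a particular solution of \eqref{ode} of the form \eqref{vinf}.
\end{proof}

\subsection{Estimate of the approximate solution in the self-similar region}

We work on $\{y\ge b^{1/2},\ r\le1\}$. Let $h$ be $b$ times a smooth positive function of $y$, chosen so that $h=1/\rho$ for $y\le1$ and $h=r^{2\nu}$ for $y\ge2$. For $y\le2$ we have $b\lesssim h\lesssim b^{1/2}$. Set
\[
\cO^K=S_0(h^{K-})+S_*(h^{K-}\la y\ra^{-2s_*+}),\qquad\text{so that}\quad\cO^K\cO^{K'}\subset\cO^{K+K'}.
\]
Since $ty^2=r^2$, Lemma \ref{lemv} gives $v_\mu,\cG_\mu\in\cO^{\mu/\nu}$, with representatives independent of $\phi$ for $y\le1$. For $y\ge2$ the mean of $v_\mu$ lies in $f_\mu(r^2)+S_0(r^{2\mu-}y^{-1})$. Define
\[
v^{ap}=\sum_{\mu\in\mathcal M}\Theta_\mu v_\mu,\qquad f^*(r)=\sum_{\mu\in\mathcal M}\Theta(r^{2\nu}/\epsilon_\mu)f_\mu(r^2),\qquad\Theta_\mu=\Theta(h/\epsilon_\mu).
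\]

\begin{lemma}\label{lemss}
If the $\epsilon_\mu$ are small enough, then $v^{ap}$ and $f^*$ vanish near $r=1$, and $|v^{ap}|\le\delta_0c_\infty/4$ for all $(t,x,\phi)$. Moreover, for every $K$:

\smallskip\noindent
{\rm(a)} $v^{ap}-\sum_{\mu<\nu K}v_\mu\in\cO^K$; in particular $v^{ap}\in\cO^a$.

\smallskip\noindent
{\rm(b)} $|(r\partial_r)^kf^*|\lesssim_k r^{2\nu a-}$, and for $y\ge2$ the mean of $v^{ap}$ lies in $f^*+S_0(r^{2\nu a-}y^{-1})$.

\smallskip\noindent
{\rm(c)} $\cE(c_\infty+v^{ap})\in S_0(h^K)+S_*(h^K\la y\ra^{2-2s_*+})$.

\smallskip\noindent
{\rm(d)} For $b^{1/2}\le y\le2b^{1/2}$, the difference $\psi_{in}-r^{-m}(c_\infty+v^{ap})$ is negligible.

\smallskip\noindent
{\rm(e)} For $b^{1/2}\le y\le2$, the function $c_\infty+v^{ap}-q_0(\rho)$ lies in $S_0(y^2\rho^{-a+})$, and its real part lies in $S_0(y^4)$.
\end{lemma}

\begin{proof}
The first assertions, (a) and (b) are properties of Borel sums. By \eqref{ode},
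\[
\cE(c_\infty+v^{ap})=\Big(\cG(v^{ap})-\sum_\mu\Theta_\mu\cG_\mu\Big)+\sum_\mu[y^2\cL,\Theta_\mu]v_\mu .
\]
By (a) and Taylor's formula, the first term lies in every $\cO^K$. For $y\ge2$ the cutoff $\Theta_\mu$ depends only on $r$. By \eqref{E}, the commutator is then of first order in $r\partial_r$, which acts on representatives as $r\partial_r+\frac{y^2}2\partial_\phi$. Thus $[y^2\cL,\Theta_\mu]v_\mu$ is bounded in
\[
S_0(h^{\mu/\nu-})+S_*(h^{\mu/\nu-}\la y\ra^{2-2s_*+})
\]
uniformly in $\epsilon_\mu$, and is supported where $h\simeq\epsilon_\mu$. This gives (c) when the $\epsilon_\mu$ are small enough.

In the region of (d), $y\simeq\rho^{-1}\simeq b^{1/2}$. Both $r^m\psi_{in}$ and $c_\infty+v^{ap}$ agree there, up to $S_0(b^{K/2-})$, with the part of \eqref{double} given by $k\le K$ and $\Re\beta\le K$. This proves (d).

In the region of (e), $h\simeq\rho^{-1}\le y$. So the tails of the expansions of $v^{ap}$ and $q_0$ lie in $S_0(y^4\rho^{-a})$ if they start late enough. The terms with $k=0$ in $\hat v_\mu$ cancel those of $q_0$. What remains of $v_\mu$ lies in $S_0(y^2\rho^{-a+})$. Its real part lies in $S_0(y^4\rho^{-a+})$, because $\Re q_1=0$.
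\end{proof}

We extend $v^{ap}$ and $f^*$ by zero to $r\ge1$.

\section{Approximate solution in the remote region}\label{remote}

The error in Lemma \ref{lemss}(c) is flat at $r=0$, but it does not tend to zero with $t$ when $r$ is fixed. The following classes measure the gain in $t/\la r\ra$ that is still needed. Let $\cA^j$ be the space of symbols that lie in
\[
S(t^jr^K)\ \text{ on }\{r\le1\}\text{ for every }K,\qquad\text{and in}\quad S\big(r^{-\frac d2}(t/r)^j\big)\ \text{ on }\{r\ge1\}.
\]
Because these symbols are flat at $r=0$, we may use $r\partial_r$ instead of $\ell\partial_x$ in the definition. Note that $tr^{-2}\cA^j\subset\cA^{j+1}$ and $\cA^{1/2}\subset S(W)$. Elements of $\bigcap_j\cA^j$ are negligible, and elements of $\cA^0$ are negligible on $\{y\le2\}$.

For $Z=\sum_kZ_k(t,r)e^{ik\phi}$ we have
\begin{equation}\label{wkb}
(i\partial_t+\Delta)Z=\sum_ke^{ik\phi}\Big[(k-k^2)\frac{r^2}{4t^2}+i\partial_t+\frac{ik}t\Big(r\partial_r+\frac d2\Big)+\Delta\Big]Z_k .
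\end{equation}
In particular, $i\partial_t+\Delta$ maps $\cA^j$ into $\cA^{j-2}$.

\begin{lemma}\label{lemout}
There is a linear operator $\mathcal T$, preserving means and oscillating parts, such that for every real $j\ge0$ and every $g\in r^{-2}\cA^j$,
\[
\mathcal Tg\in\cA^{j+1},\qquad(i\partial_t+\Delta)\mathcal Tg-g\in r^{-2}\cA^{j+1}.
\]
\end{lemma}

\begin{proof}
Write $g=\sum g_ke^{ik\phi}$ and define $\mathcal Tg=\sum Z_ke^{ik\phi}$ by
\[
Z_0=-it\int_0^1g_0(st,r)\,ds,\qquad Z_1=-it\int_0^1s^{\frac d2}g_1(st,sr)\,ds,\qquad Z_k=\frac{4t^2g_k}{(k-k^2)r^2}\quad(k\ne0,1).
\]
The operators $t\partial_t$ and $r\partial_r$ pass under the integrals. We have $Z_0\in tr^{-2}\cA^j$. The sum over $k\ne0,1$ lies in $t^2r^{-4}\cA^j\subset tr^{-2}\cA^{j+1}$. For $r\le1$, clearly $Z_1=O(t^{j+1}r^K)$. For $r\ge1$,
\[
|Z_1|\lesssim t\int_0^{1/r}s^{\frac d2}(st)^j\,ds+t\int_{1/r}^1s^{\frac d2}(sr)^{-2-\frac d2}\Big(\frac tr\Big)^j\,ds\lesssim r^{-\frac d2}\Big(\frac tr\Big)^{j+1}.
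\]
So $\mathcal Tg\in\cA^{j+1}$.

In \eqref{wkb}, the terms $k=0,1$ reproduce $g_0$ and $g_1$ up to $\Delta Z_0$ and $\Delta Z_1$, which lie in $r^{-2}\cA^{j+1}$. The other terms reproduce the $g_k$ up to an element of $(t^{-1}+r^{-2})\,tr^{-2}\cA^{j+1}\subset r^{-2}\cA^{j+1}$.
\end{proof}

\section{Approximate solution in the whole space}\label{whole}

\subsection{Proof of Proposition \ref{approx}}

Glue the first two approximations by setting
\[
\psi_0=\Theta(y/b^{1/2})\,\psi_{in}+\big(1-\Theta(y/b^{1/2})\big)\,r^{-m}(c_\infty\varpi+v^{ap}).
\]
We construct functions $\psi_j$, $j\ge0$, with the following two properties.

\smallskip\noindent
$(A_j)$ The function $\psi_j$ satisfies Proposition \ref{approx}(ii) with $(1-2^{-j-1})\delta_0$ in place of $\delta_0$.

\smallskip\noindent
$(B_j)$ Up to a negligible function, the error of $\psi_j$ is a symbol $g^{(j)}\in r^{-2}\cA^j$ whose oscillating part lies in $r^{-2}\cA^{s_*-1-}$.

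\smallskip
Property $(A_0)$ follows from Lemmas \ref{lemQ} and \ref{lemss} if $T_0$ is small. For the oscillating part, use $r^{-m+2\nu a}y^{-2s_*}=r^{-d/2}(t/r)^{s_*}$. On $\{y\ge1,\ r\le1\}$ both $r^{-1}$ and $y$ are at most $r/t$, which accounts for the $\epsilon$-losses.

By Section \ref{inner} and Lemma \ref{lemss}(c),(d), the error of $\psi_0$ is negligible for $y\le2$. For $y\ge1$ and $r\le1$ it is described by Lemma \ref{lemss}(c), with $h\simeq r^{2\nu}$. For $r\ge1$ it lies in $S_0(r^{-2-\frac{d+1}2})$. This gives $(B_0)$.

Given $\psi_j$, let
\[
\psi_{j+1}=\psi_j+Z^{(j)},\qquad Z^{(j)}=-\Theta\Big(\frac t{\epsilon_j\la r\ra}\Big)\mathcal Tg^{(j)} .
\]
By Lemma \ref{lemout}, $Z^{(j)}\in\cA^{j+1}$ and its oscillating part lies in $\cA^{s_*-}\subset S(W_*)$. The cutoff changes $\mathcal Tg^{(j)}$ only by an element of $\bigcap_K\cA^K$. We choose $\epsilon_j$ so small that $|Z^{(j)}|\le2^{-j-2}\delta_0Q_\lambda\varpi$ and that the first $j$ seminorms of $Z^{(j)}$ in $\cA^{j+1/2}$ are at most $2^{-j}$. Then $(A_{j+1})$ holds.

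Up to a negligible function, the new error is
\[
\big(g^{(j)}-(i\partial_t+\Delta)\mathcal Tg^{(j)}\big)+\int_0^1F'(\psi_j+sZ^{(j)})Z^{(j)}\,ds .
\]
The first term satisfies $(B_{j+1})$ by Lemma \ref{lemout}. Since $F'$ is homogeneous of degree $2p$ and smooth away from $0$, the symbol $F'(\psi_j+sZ^{(j)})$ lies in $S(\ell^{-2})$, and its oscillating part lies in $S(\ell^{-2}W_*/W)$. The weight $W_*/W$ is $O(t^{s_*-}r^{-C})$ for $r\le1$ and $O(r^{1/2}(t/r)^{s_*-})$ for $r\ge1$. Multiplying $\cA^1$ by it therefore gives elements of $\cA^{s_*-}$. So the second term also satisfies $(B_{j+1})$.

Let $\psi^{ap}=\psi_0+\sum_jZ^{(j)}$. Then $\psi^{ap}-\psi_j\in\cA^{j+1}$ for every $j$, and (ii) holds. For every $j$, the error $R^{ap}$ is a negligible function plus an element of $\cA^{j-1}$. This proves (i).

The correction $\psi^{ap}-\psi_0$ is negligible for $y\le2$. So (iii) follows from Section \ref{inner} and Lemma \ref{lemss}(e).

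Finally, put $\zeta^*=r^{-m}\big(c_\infty(\varpi-1)+f^*\big)$. For $y\ge2$,
\[
\psi^{ap}-Q_\lambda-\zeta^*=r^{-m}(v^{ap}-f^*)+r^{-m}(c_\infty-q_0(\rho))+(\psi^{ap}-\psi_0).
\]
Now (iv) follows from Lemma \ref{lemss}(b), from Lemma \ref{lemQ} and the bound $\rho^{-1}\le\min\{r,1\}^{2\nu}y^{-1}$, and from $\psi^{ap}-\psi_0\in\cA^1$. For $1\le y\le2$ it follows from (iii). \qed

\subsection{Sobolev estimates}

\begin{lemma}\label{lemsob}
The function $\psi^{ap}$ belongs to $C((0,T_0],H^s\cap L^\infty)$ for $0\le s<s_*$, and it is bounded in $H^s$ for $0\le s<s_c$. For $s_c<s<s_*$ we have $Q,\zeta^*\in\dot H^s$ and, as $t\to0$,
\[
\|\psi^{ap}-Q_\lambda-\zeta^*\|_{\dot H^s}\lesssim b^2\lambda^{s-s_c}+o(1).
\]
Moreover $\|\psi^{ap}-Q_\lambda\|_{L^\infty}\lesssim b^2\lambda^m+t^{-m/2}=o(\lambda^m)$.
\end{lemma}

\begin{proof}
Suppose that $f$ is supported in a ball of radius $CR$ and that $|\partial^\alpha f|\lesssim_\alpha M\,\Xi^{|\alpha|}$. Then $\|f\|_{\dot H^s}\lesssim MR^{d/2}\Xi^s$ for $s\ge0$, by interpolation. We apply this to the dyadic pieces $\ell\simeq R$ of our symbols, and to the pieces $r\simeq R$ of $\zeta^*$. We take $\Xi=1/R$ for $S_0$, and $\Xi=R/t$ for $S_*$ on $\{y\ge1\}$.

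For $s<s_*$, a symbol in $S_*(W_*)$ supported in $\{y\ge1\}$ contributes
\[
\sum_{R\gtrsim\sqrt t}(t/R)^{s_*-s-}=o(1).
\]
A symbol in $S_0(W)$ contributes
\[
\sum_{1/\lambda\lesssim R\le1}R^{s_c-s}+\sum_{R\ge1}R^{-\frac12-s},
\]
which is bounded as $t\to0$ if $s<s_c$. These series converge locally uniformly in $t$. With Proposition \ref{approx}(ii), this gives the first sentence.

Let $s_c<s<s_*$. Then $Q\in\dot H^s$, because $\sum_{R\ge1}R^{s_c-s}<\infty$. The numbers $c_R=R^{s_c-s}\min\{R,1\}^{2\nu a-}$ are summable. So $\zeta^*\in\dot H^s$ and $\|\Theta(y)\zeta^*\|_{\dot H^s}\to0$. The first class in Proposition \ref{approx}(iv) contributes $\sum_{R\gtrsim\sqrt t}c_R(\sqrt t/R)^{\epsilon_0}=o(1)$. By Proposition \ref{approx}(iii),
\[
\|\Theta(y)(\psi^{ap}-Q_\lambda)\|_{\dot H^s}\lesssim\sum_{1/\lambda\lesssim R\lesssim\sqrt t}R^{s_c-s}\,\frac{R^2}t\,(\lambda R)^{-a+}\lesssim b^2\lambda^{s-s_c}+t^{\frac12(s_*-s)-}.
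\]
Lastly, $|\psi^{ap}-Q_\lambda|\lesssim\ell^{-m}\min\{\xi,1\}$, which gives the $L^\infty$ bound.
\end{proof}

\section{Exact solution}\label{exact}

We seek $\psi=\psi^{ap}+f$. The equation becomes
\begin{equation}\label{eqf}
Pf=-R^{ap}-\mathcal Q(f),\qquad P=i\partial_t+\Delta+F'(\psi^{ap}),
\end{equation}
where $\mathcal Q(f)=F(\psi^{ap}+f)-F(\psi^{ap})-F'(\psi^{ap})f$. The operator $P$ is real linear and symmetric for the pairing $\Re\iint f\bar g$.

Let $\sH=-\Delta+\la x\ra^2$, and let $\Sigma^k$, $k\in\mathbb Z$, be the associated Sobolev scale, with norm $\|\sH^{k/2}f\|_{L^2}$. For $k\ge0$ this norm is equivalent to $\sum_{|\alpha|+|\beta|\le k}\|x^\alpha\partial^\beta f\|_{L^2}$. The operators $x_j$ and $\partial_j$ map $\Sigma^{k+1}$ to $\Sigma^k$. By Hardy's inequality, $\Sigma^1\subset\dot H^1\cap\dot H^{-1}$.

By Proposition \ref{approx}(ii), the entries of $F'(\psi^{ap})$ lie in $S(\ell^{-2})$. Lemma \ref{coer} and scaling give $\int Q_\lambda^{2p}\varphi^2\le(1-c_0)\|\nabla\varphi\|_{L^2}^2$. We fix $\delta_0$ small in terms of $c_0$ and $p$; then $\psi^{ap}$ and $T_0$ are fixed.

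\begin{proposition}[Carleman estimate]\label{carl}
There is $N_0$ such that for every $N\ge N_0$ and every $w\in C_c^\infty((0,T_0)\times\R^d)$,
\[
\|t^{N+4\nu}\nabla w\|_{L^2_tL^2_x}\le C_N\|t^NPw\|_{L^2_t\Sigma^1}.
\]
\end{proposition}

For an integer $\sigma\ge2$ and $0<T\le T_0$, let $X_N$ be the space of radial $f\in C((0,T],\Sigma^\sigma)$ with finite norm $\sup_tt^{-N}\|f(t)\|_{\Sigma^\sigma}$.

\begin{proposition}\label{inverse}
There is $N_1=N_1(\sigma)$ such that, for every $N\ge N_1$, the operator $P$ has a real linear right inverse $P^{-1}:X_{N+N_1}\to X_N$. Its norm is bounded independently of $T$.
\end{proposition}

\subsection{Proof of Proposition \ref{carl}}

Write $\|\cdot\|$ and $\la\cdot,\cdot\ra$ for the real $L^2$ norm and pairing, and $\|\varphi\|_1=\|\nabla\varphi\|$. The proof has a small parameter $\delta\in(0,1)$ and the large parameter $N$. Constants do not depend on $t$, and they depend on $\delta$ or $N$ only when a subscript says so.

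Let $\psi^{ap}=\psi_R+i\psi_I$ and set
\begin{gather*}
V_+=|\psi^{ap}|^{2p}+2p|\psi^{ap}|^{2p-2}\psi_R^2,\qquad V_-=|\psi^{ap}|^{2p}+2p|\psi^{ap}|^{2p-2}\psi_I^2,\\
B=-2p|\psi^{ap}|^{2p-2}\psi_R\psi_I,\qquad A_\pm=-\Delta-V_\pm .
\end{gather*}
With $w=u+iv$, $g_1=\Im Pw$ and $g_2=-\Re Pw$, we have
\begin{equation}\label{sys}
\partial_tu=A_-v+Bu+g_1,\qquad\partial_tv=-A_+u-Bv+g_2 .
\end{equation}

We need three facts about the coefficients. The field $2t\partial_t+r\partial_r$ annihilates $r^2/4t$, so
\begin{equation}\label{V1}
|V|+|(2t\partial_t+r\partial_r)V|\lesssim\ell^{-2}\qquad\text{for }V\in\{V_+,V_-,B\}.
\end{equation}
The functions $V_\pm$ are even in $\psi_I$, and $B$ is odd. So Proposition \ref{approx}(iii) gives, for $y\le2$,
\begin{equation}\label{V2}
V_+-(2p+1)Q_\lambda^{2p}\in S_0(\xi/t),\qquad V_--Q_\lambda^{2p}\in S_0(\xi/t),\qquad B\in S_0(1/t).
\end{equation}
Finally, $0\le V_-\le(1+C\delta_0)Q_\lambda^{2p}$. By the choice of $\delta_0$,
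\begin{equation}\label{V3}
(\varphi,\varphi')_A=\la A_-\varphi,\varphi'\ra\quad\text{is a scalar product on }\dot H^1,\qquad\|\varphi\|_A\simeq\|\varphi\|_1 .
\end{equation}

\medskip\noindent{\bf Step 1. A weight and some commutators.}
Let
\[
\theta=1-(1+\xi/\eta)^{-\delta},\qquad\text{where }\eta>0\text{ is defined by }(1+1/\eta)^{-\delta}=\tfrac12 .
\]
This is a concave increasing function of $\xi$ that vanishes at $\xi=0$. Hence
\begin{equation}\label{theta}
\tfrac12\min\{\xi,1\}\le\theta\le\min\{1,C_\delta\xi\},\qquad|\nabla\theta|\le2\min\{\delta,\theta\}/\ell .
\end{equation}
By Hardy's inequality, multiplication by $\theta$ and by $b^2/\theta$ is uniformly bounded on $\dot H^1$. Multiplication by $t\partial_t(\theta^2)$ has norm at most $C_\delta$. Also $\|\theta\nabla\varphi\|+\|\theta\varphi/r\|\lesssim\|\theta\varphi\|_1$.

With $\Theta=\Theta(y)$, introduce the antisymmetric operator
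\[
D=\frac\kappa t\Big(\Theta\,x\cdot\nabla+\frac12\dv(\Theta x)\Big).
\]
Put $G=B+D$ and
\[
R_\pm=t[\partial_t+D,A_\pm]+2\kappa A_\pm,\qquad R_G=t[\partial_t+D,G]+2\kappa G .
\]
We claim that
\begin{align}
|\la R_\pm\varphi,\varphi\ra|&\lesssim\|\theta\varphi\|_1^2,\label{c1}\\
|\la G\varphi,\varphi'\ra|&\lesssim t^{-\frac12}\|\theta^{\frac12}\varphi\|\,\|\varphi'\|_1,\label{c2}\\
|\la R_G\varphi,\varphi'\ra|&\lesssim t^{-\frac12}\|\theta^{\frac12}\varphi\|\,\|\varphi'\|_1+\|\theta\varphi\|_1\|\theta\varphi'\|_1 .\label{c3}
\end{align}

Let $Y=t\partial_t+\kappa\Theta r\partial_r+2\kappa$. Integration by parts gives
\[
\la R_\pm\varphi,\varphi\ra=2\kappa\int\big((1-\Theta)|\nabla\varphi|^2-y\Theta'|\partial_r\varphi|^2\big)+\frac\kappa2\int\varphi^2\Delta\dv(\Theta x)-\int(YV_\pm)\varphi^2 .
\]
The first two integrands live on $\{y\ge1\}$, where $\theta\ge\frac12$, so these terms are $O(\|\theta\varphi\|_1^2)$. We have $YQ_\lambda^{2p}=0$ for $y\le1$, and $\xi/t=\xi^2/\ell^2$. Using \eqref{V2} for $y\le2$ and \eqref{V1} for $y\ge2$, we get
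\begin{align*}
YV_\pm&=-\tfrac12r\partial_r\big((1-\Theta)V_\pm\big)+O(\theta^2r^{-2}),\\
YB&=-\tfrac12r\partial_r\big((1-\Theta)B\big)+O(t^{-\frac12}\theta^{\frac12}r^{-1}).
\end{align*}
If $|V|\lesssim r^{-2}$, another integration by parts gives
\[
\Big|\int r\partial_r\big((1-\Theta)V\big)\varphi\varphi'\Big|\lesssim\|\theta\varphi\|_1\|\theta\varphi'\|_1 .
\]
This proves \eqref{c1}.

Next, we have the pointwise bounds $r|B|\lesssim t^{-1/2}\theta^{1/2}$ and $|D\varphi'|\lesssim t^{-1/2}\theta^{1/2}(|\nabla\varphi'|+|\varphi'|/r)$. With Hardy's inequality they give \eqref{c2}. Finally, $R_G=YB+(t\partial_tD+2\kappa D)$, and the last operator has the same form as $D$ with a different cutoff. This gives \eqref{c3}.

\medskip\noindent{\bf Step 2. The convexity identity.}
Set
\[
\Omega=N/t,\qquad n=2N+2\kappa,\qquad z=A_-^{-1}u\in\dot H^1,\qquad e=v+\Omega z,
\]
and
\[
E=\la A_+u,u\ra+\la A_-v,v\ra+2\la Gu,v\ra,\qquad I=\la u,v\ra=(z,v)_A,\qquad M=\|z\|_A^2 .
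\]
By \eqref{V1} and an integration by parts, $A_-(t):\dot H^1\to\dot H^{-1}$ is locally Lipschitz and weakly $C^1$ in $t$. So $M$ is $C^1$. We write $\equiv$ and $\succeq$ for $=$ and $\ge$ up to terms containing $g_1$ or $g_2$; those terms are collected in Step 4.

The system \eqref{sys} can be written
\[
(\partial_t+D)u\equiv A_-v+Gu,\qquad(\partial_t+D)v\equiv-A_+u-G^*v .
\]
Since $D$ is antisymmetric, $\frac d{dt}\la\varphi,\varphi'\ra$ may be computed with $\partial_t+D$ in place of $\partial_t$. This yields
\begin{align*}
t\dot E&\equiv-2\kappa E+\la R_+u,u\ra+\la R_-v,v\ra+2\la R_Gu,v\ra,\\
\dot I&\equiv\|v\|_A^2-\la A_+u,u\ra=2\|v\|_A^2+2\la Gu,v\ra-E,\\
t\dot M&\equiv2tI+2t\la Gu,z\ra+2\kappa M-\la R_-z,z\ra .
\end{align*}
For $\mathcal F=E+2\Omega I+2\Omega^2M$, the indefinite term $E$ cancels. Using $2\kappa-1=2\nu$, we obtain
\begin{equation}\label{key}
\begin{aligned}
(t\partial_t+n)\mathcal F\equiv{}&4N\|e\|_A^2+4\nu\Omega(z,e)_A+4\nu\Omega^2\|z\|_A^2\\
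&+4N\la Gu,e\ra+\la R_+u,u\ra+\la R_-v,v\ra+2\la R_Gu,v\ra-2\Omega^2\la R_-z,z\ra .
\end{aligned}
\end{equation}

Define
\[
\cN^2=N\|e\|_A^2+\Omega^2\|z\|_A^2,\qquad\cU=\|\theta u\|_1,\qquad\cV=\Omega\|\theta z\|_A .
\]
For $N\ge\nu$, the first line on the right of \eqref{key} is at least $2\min\{1,\nu\}\cN^2$. This is where $\nu>0$ enters the linear estimate. We also have
\begin{equation}\label{aux1}
\|e\|_A\le N^{-\frac12}\cN,\qquad\|v\|_A+\cV\lesssim\cN,\qquad\|\theta v\|_A\le\cV+CN^{-\frac12}\cN,
\end{equation}
and
\begin{equation}\label{aux2}
t^{-1}\|\theta^{\frac12}u\|^2=t^{-1}(z,\theta u)_A\lesssim N^{-1}\cN\cU .
\end{equation}
By \eqref{c1}--\eqref{c3}, the second line of \eqref{key} is therefore
\[
O\big(\cN^{\frac32}\cU^{\frac12}+\cU^2+\cV^2+N^{-1}\cN^2\big).
\]
By Young's inequality there are $c_1,C_1>0$, independent of $\delta$ and $N$, such that for large $N$
\begin{equation}\label{ineq1}
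(t\partial_t+n)\mathcal F\succeq c_1\cN^2-C_1(\cU^2+\cV^2).
\end{equation}

\medskip\noindent{\bf Step 3. A localized virial identity.}
Let $J=\la\theta^2u,v\ra$. By \eqref{sys},
\[
-(t\partial_t+n)\frac Jt\equiv\la A_+u,\theta^2u\ra-\la A_-v,\theta^2v\ra-2\Omega J-\frac{2\nu}tJ-\la\partial_t(\theta^2)u,v\ra .
\]
We use the identity $\la A_\pm\varphi,\theta^2\varphi\ra=\la A_\pm(\theta\varphi),\theta\varphi\ra-\|\varphi\nabla\theta\|^2$. By \eqref{V1} and \eqref{theta},
\[
\theta^2|V_+|+|\nabla\theta|^2\lesssim\theta^2\ell^{-2}\le C_\delta\theta/t .
\]
So \eqref{aux2} and \eqref{aux1} give
\[
\la A_+u,\theta^2u\ra\ge\cU^2-C_\delta N^{-1}\cN\cU,\qquad
\la A_-v,\theta^2v\ra\le\|\theta v\|_A^2\le\cV^2+CN^{-\frac12}\cN^2 .
\]
Since $|\nabla\theta|\le2\delta/r$, Hardy's inequality gives
\[
-2\Omega J=2\Omega^2(z,\theta^2z)_A-2\Omega(z,\theta^2e)_A\ge2\cV^2-C(\delta^2+N^{-\frac12})\cN^2 .
\]
The last two terms in the identity for $J$ are bounded by $C_\delta t^{-1}\|z\|_A\|v\|_A\le C_\delta N^{-1}\cN^2$. Altogether,
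\begin{equation}\label{ineq2}
-(t\partial_t+n)\frac Jt\succeq\frac12(\cU^2+\cV^2)-\big(C\delta^2+C_\delta N^{-\frac12}\big)\cN^2 .
\end{equation}

\medskip\noindent{\bf Step 4. Conclusion.}
Let $\mathcal H=\mathcal F-4C_1J/t$. Fix $\delta$ small, and then take $N$ large. By \eqref{ineq1} and \eqref{ineq2},
\[
(t\partial_t+n)\mathcal H\succeq c(\cN^2+\cU^2)
\]
for some $c>0$. The omitted terms are
\begin{multline*}
2t\la A_-v+Gu,g_2\ra+2t\la A_+u+G^*v,g_1\ra+2N\big(\la g_1,v\ra+\la u,g_2\ra\big)\\
+4N\Omega\la g_1,z\ra-4C_1\big(\la\theta^2g_1,v\ra+\la\theta^2u,g_2\ra\big).
\end{multline*}
We have $\|u\|_1\lesssim b^{-2}\cU$ and $\|u\|_{\dot H^{-1}}\simeq\|z\|_A$. Together with \eqref{c2}, \eqref{aux1} and \eqref{aux2}, this bounds the omitted terms by $C_Nb^{-2}\|Pw\|_{\Sigma^1}(\cN+\cU)$.

Multiply by $t^{n-1}$ and integrate. Since $w$ has compact support in time, $\int\partial_t(t^n\mathcal H)\,dt=0$. The Cauchy--Schwarz inequality then gives
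\[
\int t^{n-1}b^4\|\nabla w\|^2\,dt\lesssim\int t^{n-1}(\cN^2+\cU^2)\,dt\le C_N\int t^{n-1}b^{-4}\|Pw\|_{\Sigma^1}^2\,dt .
\]
As $n-1=2N+2\nu$, this is the claim with $N-\nu$ in place of $N$. \qed

\subsection{Proof of Proposition \ref{inverse}}

Let $g\in X_{N+N_1}$ and $N'=N+N_1-4\nu$. Below, the exponents $C$ in $t^{-C}$ do not depend on $N$, and no constant depends on $T$.

\medskip\noindent{\bf Step 1. A weak solution.}
For radial $w\in C_c^\infty((0,T)\times\R^d)$, Hardy's inequality and Proposition \ref{carl} give
\[
\Big|\Re\iint g\bar w\Big|\le C_N\|g\|_{X_{N+N_1}}\|t^{N'}Pw\|_{L^2_t\Sigma^1}.
\]
So $Pw\mapsto\Re\iint g\bar w$ is a bounded functional on a subspace of the real Hilbert space $t^{-N'}L^2_t\Sigma^1_{rad}$. Extend it by zero on the orthogonal complement. It is represented by a radial $f$, depending linearly on $g$, with
\begin{equation}\label{weak}
Pf=g,\qquad\|t^{-N'}f\|_{L^2_t\Sigma^{-1}}\le C_N\|g\|_{X_{N+N_1}}.
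\end{equation}

\medskip\noindent{\bf Step 2. A scalar propagator.}
Write $Pf=P_1f+V_2\bar f$, where
\[
P_1=i\partial_t+\Delta+V_1,\qquad V_1=(p+1)|\psi^{ap}|^{2p},\qquad V_2=p|\psi^{ap}|^{2p-2}(\psi^{ap})^2 .
\]
Call a function $V$ \emph{tame} if $|\partial_x^\alpha V|\le C_\alpha t^{-C_\alpha}\la x\ra^{|\alpha|}$ for all $\alpha$. By the Leibniz rule and duality, multiplication by a tame function has norm $O(t^{-C})$ on each $\Sigma^k$. Since $V_j\in S(\ell^{-2})$, the functions
\[
V_j,\qquad\la x\ra^2V_j,\qquad\nabla V_j,\qquad\Delta V_j,\qquad\partial_tV_j
\]
are tame.

The propagator $U(t,t')$ of $P_1$ is unitary on $L^2$, because $V_1$ is real. We claim that
\begin{equation}\label{prop}
\|U(t,t')\|_{\Sigma^k\to\Sigma^k}\le C_k\min\{t,t'\}^{-C_k},\qquad k\in\mathbb Z .
\end{equation}
Let $|\alpha|+|\beta|=k\ge1$. The commutator $[P_1,x^\alpha\partial^\beta]$ is a combination of operators $x^{\alpha'}\partial^{\beta'}$ with $|\alpha'|+|\beta'|=k$ and $|\alpha'|=|\alpha|-1$, plus an operator from $\Sigma^{k-1}$ to $L^2$ of norm $O(t^{-C})$. Induction on $k$, and then on $|\alpha|$, gives \eqref{prop} for $k\ge0$. Duality gives it for $k<0$.

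\medskip\noindent{\bf Step 3. Gain of regularity.}
We remove the term $V_2\bar f$ by the change of unknown
\[
\tilde f=f-\tfrac12V_2\sH^{-1}\bar f .
\]
Since $i\partial_t\bar f=\Delta\bar f+V_1\bar f+\bar V_2f-\bar g$, we have
\begin{multline*}
P_1(V_2\sH^{-1}\bar f)=V_2(\Delta\sH^{-1}+\sH^{-1}\Delta)\bar f+\big((P_1V_2)+2\nabla V_2\cdot\nabla\big)\sH^{-1}\bar f\\
+V_2\sH^{-1}(V_1\bar f+\bar V_2f-\bar g).
\end{multline*}
Moreover,
\[
\Delta\sH^{-1}+\sH^{-1}\Delta=-2+2\la x\ra^2\sH^{-1}+\sH^{-1}(4x\cdot\nabla+2d)\sH^{-1}.
\]
The term $-2$ cancels $V_2\bar f$, and we are left with
\[
P_1\tilde f=\tilde g:=g+\tfrac12V_2\sH^{-1}\bar g+\mathcal Kf,\qquad\|\mathcal K(t)\|_{\Sigma^k\to\Sigma^{k+1}}\le C_kt^{-C_k}.
\]

We have $\tilde f\in C((0,T],\Sigma^{-3})$, and Duhamel's formula holds in that space. By \eqref{weak}, there is a sequence $t'\to0$ along which $\|\tilde f(t')\|_{\Sigma^{-1}}=O((t')^{N'-C})$. If $N_1$ is large, \eqref{prop} shows that $U(t,t')\tilde f(t')\to0$ along this sequence. Therefore
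\[
\tilde f(t)=-i\int_0^tU(t,t')\tilde g(t')\,dt' .
\]

Suppose that $f\in t^{N''}L^2_t\Sigma^k$, with $-1\le k<\sigma$ and $N''$ large. The last formula shows that $\tilde f$ is continuous in $\Sigma^{k+1}$, with norm $O(t^{N''-C})$. Hence $f=\tilde f+\frac12V_2\sH^{-1}\bar f$ lies in $t^{N''-C}L^2_t\Sigma^{k+1}$. After $\sigma+1$ steps, $f\in t^{N'-C}L^2_t\Sigma^\sigma$, and $\tilde f$ is continuous in $\Sigma^\sigma$ with norm $O(t^{N'-C})$.

The equation now gives $\partial_tf\in t^{N'-C}L^2_t\Sigma^{\sigma-2}$. So $f$ is continuous in $\Sigma^{\sigma-2}$, with norm $O(t^{N'-C})$. Using $f=\tilde f+\frac12V_2\sH^{-1}\bar f$ once more, we get the same in $\Sigma^\sigma$. All these bounds are linear in $\|g\|_{X_{N+N_1}}$. It remains to take $N_1$ larger than $N_0+4\nu$ plus the total loss. \qed

\subsection{Proof of Theorem \ref{main}}

Fix an integer $\sigma\ge\max\{2d+4,s_*\}$. We have $W^{-1}\lesssim\la x\ra^{(d+1)/2}$, so the Sobolev embedding gives
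\begin{equation}\label{sup}
\|W^{-1}\partial^\beta f\|_{L^\infty}\lesssim\|f\|_{\Sigma^\sigma}\qquad\text{for }|\beta|\le\sigma/2 .
\end{equation}
In particular, $|f|\le\frac12|\psi^{ap}|$ when $f$ is small in $\Sigma^\sigma$. For two such functions $f$ and $f'$, put $f_s=f'+s(f-f')$. Then
\[
\mathcal Q(f)-\mathcal Q(f')=\int_0^1\!\!\int_0^1F''(\psi^{ap}+s'f_s)[f_s,f-f']\,ds'\,ds .
\]

We have $|F^{(j)}(u)|\lesssim_j|u|^{2p+1-j}$, $|\partial^\beta\psi^{ap}|\lesssim t^{-C}W\la x\ra^{|\beta|}$, and $W^{2p}\le\lambda^2$. So the derivative $\partial^\beta$ of the integrand is bounded by a finite sum of terms
\[
t^{-C}\la x\ra^{|\beta_0|}\,|\partial^{\beta_1}f_{(1)}|\prod_{l=2}^j\frac{|\partial^{\beta_l}f_{(l)}|}W,\qquad j\ge2,\quad\sum_{l=0}^j|\beta_l|=|\beta| .
\]
Here one of the $f_{(l)}$ is $f-f'$, the others are $f_s$, and $|\beta_1|\ge|\beta_l|$ for $l\ge2$. If $|\beta|\le\sigma$, then \eqref{sup} applies to each factor with $l\ge2$. Hence, for some $N_2$,
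\[
\|\mathcal Q(f)-\mathcal Q(f')\|_{\Sigma^\sigma}\lesssim t^{-N_2}\big(\|f\|_{\Sigma^\sigma}+\|f'\|_{\Sigma^\sigma}\big)\|f-f'\|_{\Sigma^\sigma}.
\]

Take $N=N_1+N_2+1$. Since $R^{ap}$ is negligible, $\|R^{ap}\|_{X_{N+N_1}}\lesssim T$. By the last estimate, $\mathcal Q$ maps the unit ball of $X_N$ into $X_{N+N_1}$ with Lipschitz constant $O(T)$, and $\mathcal Q(0)=0$. By Proposition \ref{inverse}, the map
\[
f\longmapsto-P^{-1}\big(R^{ap}+\mathcal Q(f)\big)
\]
is a contraction of this ball when $T$ is small. Its fixed point solves \eqref{eqf} and satisfies $\|f(t)\|_{\Sigma^\sigma}\le t^N$.

Thus $\psi=\psi^{ap}+f$ solves \eqref{NLS}. It is a classical solution, because $f\in C((0,T],\Sigma^\sigma)$ and $\partial_tf\in C((0,T],\Sigma^{\sigma-2})$. The remainder $f$ tends to zero in $H^\sigma\subset L^\infty$, so $\psi$ inherits the estimates of Lemma \ref{lemsob}. They give the stated regularity and (ii).

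For $\zeta=\psi-Q_\lambda$ they also give $\|\zeta\|_{L^\infty}=o(\lambda^m)$ and
\[
\|\zeta(t)-\zeta^*\|_{\dot H^s}\lesssim t^{2\nu}\lambda^{s-s_c}+o(1),\qquad s_c<s<s_* .
\]
Since $\|Q_\lambda\|_{L^\infty}=\lambda^m$ and $\|Q_\lambda\|_{\dot H^s}=\lambda^{s-s_c}\|Q\|_{\dot H^s}$, this proves (i). It proves (iii) as well, because $t^{2\nu}\lambda^{s-s_c}\to0$ when $s-s_c<\frac{4\nu}{1+2\nu}$. \qed

\appendix

\section{Coercivity of $L_-$}

\begin{lemma}\label{coer}
Under \eqref{super} there is $c_0>0$ such that $\la L_-\varphi,\varphi\ra\ge c_0\|\nabla\varphi\|_{L^2}^2$ for all real $\varphi\in\dot H^1(\R^d)$.
\end{lemma}

\begin{proof}
By density we may take $\varphi=Qh$ with $h\in C_c^\infty$. Since $L_-Q=0$ and $Q\simeq\la x\ra^{-m}$,
\[
\la L_-\varphi,\varphi\ra=\int Q^2|\nabla h|^2\simeq\int\la x\ra^{-2m}|\nabla h|^2 .
\]
We have $\dv(x\la x\ra^{-2m-2})\ge2(s_c-1)\la x\ra^{-2m-2}$. Multiplying by $h^2$ and integrating by parts, we get
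\[
(s_c-1)\int\la x\ra^{-2m-2}h^2\le\int\la x\ra^{-2m-1}|h||\nabla h| .
\]
By the Cauchy--Schwarz inequality,
\[
\int Q^{2p}\varphi^2\simeq\int\la x\ra^{-2m-2}h^2\lesssim\la L_-\varphi,\varphi\ra .
\]
The lemma follows, since $\|\nabla\varphi\|_{L^2}^2=\la L_-\varphi,\varphi\ra+\int Q^{2p}\varphi^2$.
\end{proof}

\end{document}
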